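\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\Prob}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cay}{Cay}

\title{Abelian Spectral and Coboundary Expanders\\ of Polylogarithmic Degree}
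\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\lambda>0$ we construct explicit $2$-dimensional Cayley complexes over $\F_2^n$, of degree polynomial in $n$, that are $\lambda$-local spectral expanders and $\beta$-coboundary expanders over every group. The constant $\beta>0$ is absolute. Dikstein, Liu and Wigderson obtained both kinds of expansion with degree $2^{\Theta(n)}$ and $\lambda$ slightly below $\frac12$. Hopkins and Ray obtained them, without Cayley symmetry, with degree $\exp(O_\lambda(\sqrt{\log N}))$ on $N$ vertices. Our degree is polylogarithmic in $N$.

We start from the code behind Mao's recent local spectral expanders, and prove that it is locally testable with three queries and constant soundness. We then show that adding two independent parity checks of this code produces the triangles of a coboundary expander.

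Two short arguments complement the construction. Every Cayley coboundary expander over $\F_2^n$ has degree $\Omega(n^{3/2})$, so linear degree is impossible. Our complexes also have isoperimetric constant $\Omega_\lambda(n/\log n)$, so a bounded isoperimetric constant is not necessary for coboundary expansion. This answers a question of Dikstein, Liu and Wigderson.
\end{abstract}

\tableofcontents

\section{Introduction}

In graphs, spectral and combinatorial expansion are two views of one property, and that property is available in a very simple setting. A Cayley graph of $\F_2^n$ expands exactly when its generators define a code of good distance, and $O(n)$ random generators suffice \cite{AR94}.

For simplicial complexes the two views separate \cite{GW16}. One leads to \emph{local spectral expansion} and the other to \emph{coboundary expansion} \cite{LM06,Gro10}. Some of the main applications of high dimensional expanders (HDXs), such as low soundness agreement tests and short PCPs, rely on both \cite{DDL24,BLM24,BMVY25}. Sparse complexes with both properties are hard to find, especially when coboundary expansion is required over every coefficient group. Such a complex must in particular be simply connected.

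Dikstein, Liu and Wigderson \cite{DLW25} asked how much of this can be achieved over $\F_2^n$. They gave one construction with strong spectral expansion, and a second, much denser one with coboundary expansion and weak spectral expansion. In this work we show that in dimension two a single complex of degree $\mathrm{poly}(n)$ has the strong form of both properties.

Throughout, a complex $X$ is pure and $2$-dimensional, and carries a probability distribution on its triangles. This induces distributions on edges and vertices. The \emph{link} of a vertex $v$ is the weighted graph formed by the edges $\{u,w\}$ for which $\{v,u,w\}$ is a triangle. A \emph{Cayley complex} over $\F_2^n$ is a complex whose underlying graph is a Cayley graph of $\F_2^n$, in which the weight of an edge depends only on its generator. Its \emph{degree} is the number of generators. The complexes we construct are fully invariant under translations.

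\subsection{Spectral and coboundary expanders}

For a weighted graph $G$, let $\lambda(G)$ be the norm of its random walk operator on functions of mean zero.

\begin{definition}[Local spectral expansion]
A complex is a \emph{$\lambda$-local spectral expander} if it is connected and every vertex link $G$ has $\lambda(G)\le\lambda$.
\end{definition}

Let $\Gamma$ be a group. A \emph{cochain} assigns an element $f(u,v)=f(v,u)^{-1}\in\Gamma$ to every directed edge. It is a \emph{coboundary} if $f(u,v)=g(u)g(v)^{-1}$ for some function $g$ on the vertices. We write $\wt(\delta f)$ for the probability that $f(u,v)f(v,w)f(w,u)\neq1$ on a random triangle. We write $\dist(f,B^1)$ for the least probability that $f$ differs from a coboundary on a random edge.

\begin{definition}[Coboundary expansion]
A complex is a \emph{$\beta$-coboundary expander} if $\wt(\delta f)\ge\beta\cdot\dist(f,B^1)$ for every group $\Gamma$ and every $\Gamma$-valued cochain $f$.
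\end{definition}

\paragraph{Previous constructions.}
Golowich \cite{Gol23} constructed Cayley $\lambda$-local spectral expanders over $\F_2^n$ of degree $2^{O(\sqrt n)}$, for every $\lambda>0$ and in every dimension. This was improved to $2^{n^{c}}$ for every $c>0$ in \cite{DLW25}. In dimension two, Mao \cite{Mao26} reached degree $\mathrm{poly}(n)$. These results are purely spectral. The Johnson complexes of \cite{DLW25} are $\Omega(c)$-coboundary expanders and $\frac{1-c}{2}$-local spectral expanders, of degree $\binom{n}{cn}$.

If the Cayley structure is dropped, bounded degree constructions are known for restricted coefficient groups \cite{CL25,DDL24,BLM24,DOV26}; see also \cite{OAI26} for coefficients in $\F_2$ and arbitrary dimension. For all groups at once, Hopkins and Ray \cite{HR26} gave complexes on $N$ vertices of degree $\exp(O_\lambda(\sqrt{\log N}))$, in every dimension.

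\paragraph{Our result.}

\begin{theorem}\label{thm:main}
There is an absolute constant $\beta>0$ such that the following holds. For every $\lambda\in(0,\frac12)$ there is an explicit infinite family of $2$-dimensional Cayley complexes over $\F_2^n$, of degree $n^{O(\log(1/\lambda))}$, that are $\lambda$-local spectral expanders and $\beta$-coboundary expanders.
\end{theorem}

Explicit means that the generators and the weighted link can be listed in time $\mathrm{poly}(n)$ for fixed $\lambda$. We stress that $\beta$ does not deteriorate as $\lambda\to0$.

\paragraph{Proof overview.}
We borrow our basic object from \cite{Mao26}. It is the space of functions on $\F_q^k$ that are affine along $O(k)$ special directions, which come from the rational points of a curve. Mao showed that this space has dimension $2^{\Omega(k)}$. Our group $M\cong\F_2^n$ is its dual. We call the nonzero multiples of point evaluations \emph{atoms}. Atoms on a special line satisfy many relations $s+s'+s''=0$, and these relations form an expander.

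Our first step is to prove that these relations are a sound linearity test (Theorem~\ref{thm:ltc}). A decoding argument corrects an almost linear function so that it satisfies all the relations in \emph{most} directions. We then prove an algebraic rigidity statement: a function that is affine along most of the special directions is affine along all of them.

Local testability handles cochains that are translation invariant and take values in a vector space over $\F_2$. To handle the others, we take as generators the sums of \emph{two} atoms, and as triangles the sums of two independent relations. Both atoms move in every triangle, so spectral expansion is retained. We view a cochain as a lift of each generator to a wreath product, and proceed as follows.
\begin{enumerate}
\item We extract a lift $\pi_s$ of every atom, so that the lift of $s+t$ is usually close to $\pi_s\pi_t$. Since $s+t=t+s$, the $\pi_s$ almost commute.
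\item We correct the $\pi_s$ so that most pairs commute exactly.
\item We show that most of the corrected lifts lie in a single abelian group, and apply the linearity test with this group as the alphabet.
\end{enumerate}

Several of the tools are familiar. The first step uses the self-correction of Blum, Luby and Rubinfeld \cite{BLR93}. Our two decoding arguments combine local minimality \cite{KKL16,EK16}, the grid argument of low degree testing \cite{RS96}, and the propagation of errors along parallel faces \cite{DELLM22}. Sums of two generators were used to build hypergraph expanders by Conlon \cite{Con19}. His triangles keep one summand fixed, which forces a link eigenvalue of about $\frac12$.

\subsection{Degree and isoperimetry}

It is asked in \cite{DLW25} whether nontrivial abelian Cayley HDXs need degree $\omega(n)$. For coboundary expanders the answer is yes.

\begin{theorem}\label{thm:lower}
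Let $n\ge4$. A connected Cayley complex over $\F_2^n$ with $H^1(X,\F_2)=0$ has degree at least $n^{3/2}/6$.
\end{theorem}

Coboundary expansion is often proved by Gromov's cone method, which rests on an isoperimetric inequality. We say that $X$ satisfies an \emph{$R$-isoperimetric inequality} if every closed walk of length $\ell$ can be contracted across at most $R\ell$ triangles. Another question in \cite{DLW25} is whether such an inequality is necessary. We show that $R$ cannot be bounded in terms of $\beta$ and $\lambda$.

\begin{theorem}\label{thm:iso}
The complexes of Theorem~\ref{thm:main} satisfy an $R$-isoperimetric inequality only for $R=\Omega_\lambda(n/\log n)$.
\end{theorem}

\subsection{Open questions}

\paragraph{Higher dimensions.}
Our results are confined to dimension two. We do not settle whether polynomial degree is possible for every dimension and every $\lambda$, even for spectral expansion alone.

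\paragraph{The optimal degree.}
Our exponent grows with $1/\lambda$, as does Mao's. Is this necessary? Theorem~\ref{thm:lower} says nothing about complexes with nonzero cohomology, and we have no superlinear bound for them however small $\lambda$ is. Finally, our complexes are weighted, and it would be nice to have a version with uniform weights.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} contains the background. In Section~\ref{sec:construction} we define the complexes and bound their degree and spectral expansion. Section~\ref{sec:ltc} proves local testability, and Section~\ref{sec:cob} proves coboundary expansion. Theorem~\ref{thm:iso} is proved in Section~\ref{sec:iso}. Appendix~\ref{app:small} contains a standard lemma on small cochains, and Appendix~\ref{app:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and expansion}

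We think of a weighted graph as an exchangeable pair of random vertices $(u,u')$, and call it a \emph{$\lambda$-expander} if $\lambda(G)\le\lambda$. Let $A$ be its random walk operator. Then $\langle w,Aw'\rangle\le\E w\cdot\E w'+\lambda\|w\|\|w'\|$ for all real functions $w,w'$. In particular,
\begin{equation}\label{eq:mix}
\langle w,Aw\rangle\le(\E w+\lambda)\E w\qquad\text{whenever }0\le w\le1.
\end{equation}
The indicator of a set of measure $p$ satisfies $\langle w,Aw\rangle\le p^2+\lambda(p-p^2)$. Summing this over the level sets of any labeling $\Psi$ of the vertices gives
\begin{equation}\label{eq:poincare}
\Prob[\Psi(u)\ne\Psi(u')]\ge(1-\lambda)\Prob[\Psi(u)\neq\Psi(\tilde u)],
\end{equation}
where $\tilde u$ is an independent copy of $u$. A tensor product of $\lambda$-expanders is a $\lambda$-expander.

\subsection{Cayley complexes}

Let $M$ be a finite vector space over $\F_2$. A \emph{triple distribution} on $M$ is a distribution on triples $(x,x',x'')$ of nonzero vectors with sum zero, which is invariant under permuting the entries, and whose entries generate $M$. Its \emph{graph} is the weighted graph $(x,x')$.

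A triple distribution defines a Cayley complex whose random ordered triangle is $(v,v+x,v+x')$, with $v\in M$ uniform. This law is invariant under permuting the three vertices. Every vertex link is isomorphic to the graph of the distribution.

\begin{claim}\label{claim:bias}
If the graph of a triple distribution is a $\lambda$-expander, then the Cayley graph of $M$ with random generator $x$ is a $2\lambda$-expander.
\end{claim}
\begin{proof}
Let $\chi$ be a nontrivial character of $M$, and let $b=\E\chi(x)<1$. We have $b=\E\chi(x'')=\E\chi(x)\chi(x')$. Hence $|b-b^2|\le\lambda(1-b^2)$, and so $|b|\le\lambda(1+b)\le2\lambda$.
\end{proof}

\subsection{Cochains as lifts}\label{sec:lifts}

Fix a group $\Gamma$. A \emph{lift} of $x\in M$ is a pair $(x,c)$ with $c:M\to\Gamma$. We think of $c(v)$ as the label on the edge from $v$ to $v+x$. The lifts form a group $\cG$ under
\[(x,c)\cdot(y,c')=\big(x+y,\ v\mapsto c(v)c'(v+x)\big).\]
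The distance between two lifts $(x,c),(x,c')$ of the same vector is $\Prob_v[c(v)\ne c'(v)]$. Lifts of different vectors are at distance $1$. This metric is invariant under left and right multiplication. A lift is \emph{involutive} if its square is $1$.

A cochain $f$ on the complex of a triple distribution is the same as a choice of an involutive lift $\Lambda(x)=(x,v\mapsto f(v,v+x))$ for every generator $x$. In this language,
\begin{equation}\label{eq:wt}
\wt(\delta f)=\E\dist\big(\Lambda(x)\Lambda(x'),\Lambda(x+x')\big).
\end{equation}
A \emph{section} is a homomorphism $\sigma:M\to\cG$ such that $\sigma(x)$ is a lift of $x$ for all $x$. Every section defines a coboundary. Indeed, if $\sigma(x)=(x,c_x)$, then $\sigma(v+x)=\sigma(v)\sigma(x)$ gives $c_x(v)=c_v(0)^{-1}c_{v+x}(0)$.

\subsection{Algebraic curves}

Let $K$ be the function field of a smooth, projective, absolutely irreducible curve of genus $g\ge1$ over $\F_q$, with $q$ even. Fix a rational point $P_\infty$. Let $L_m\subseteq K$ be the space of functions with a pole of order at most $m$ at $P_\infty$ and no other poles. We use the following facts \cite{Sti09}.
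\begin{enumerate}
\item A nonzero element of $L_m$ has at most $m$ zeros.
\item For $m\ge2g-1$ we have $\dim L_m=m-g+1$. Thus every $m\ge2g$ is the pole order of some element of $L_m$.
\item If $h\in K$ is not a square, then $K/\F_q(h)$ is separable. Thus $h-h(Q)$ has a simple zero at $Q$ for all but finitely many points $Q$ of the curve over $\overline{\F}_q$.
\end{enumerate}

\begin{theorem}[\cite{GS96}]\label{thm:gs}
For every square prime power $q$ there is an explicit sequence of curves over $\F_q$ with $g\to\infty$ and $(\sqrt q-1-o(1))g$ rational points.
\end{theorem}

For fixed $q$, bases of the spaces $L_{O(g)}$ on these curves, and their values at the rational points, can be computed in time $\mathrm{poly}(g)$ (\cite{Shum01}, see also \cite[Section 4.1]{Mao26}). We write $\Tr$ for the trace from $\F_q$ to $\F_2$.

\section{The complexes and their local spectral expansion}\label{sec:construction}

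For the rest of the paper $q$ is a power of $4$, and
\[\eps=12/\sqrt q\le1/100.\]
We fix a curve from Theorem~\ref{thm:gs} and a set $J$ of rational points other than $P_\infty$, with $|J|\ge g\sqrt q/2=6g/\eps$. Such a set exists once $g$ is large. From these data we build a Cayley complex $X$ over a group $M\cong\F_2^n$ and prove the following.

\begin{theorem}\label{thm:formal}
There are absolute constants $\eps_0,\beta>0$ such that if $\eps\le\eps_0$ then:
\begin{enumerate}
\item $n\ge2^g$, and $X$ has degree at most $n^{14\log_2q}$.
\item $X$ is a $3\eps$-local spectral expander.
\item $X$ is a $\beta$-coboundary expander.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:formal}]
Take the least $q$ with $\eps\le\min\{\eps_0,\lambda/3,1/100\}$, and let $g\to\infty$. Then $\log q=O(\log(1/\lambda))$. Given the curve, the construction below involves only enumeration and Gaussian elimination on sets of size $q^{O(g)}=\mathrm{poly}(n)$.
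\end{proof}

We prove the first two items in this section, and the third in Section~\ref{sec:cob}.

\subsection{Atoms and planes}

The material in this subsection is due to Mao \cite{Mao26}, up to the choice of parameters and the fact that we use all the relations on a line. We include the short proofs.

Let $L=L_{6g}$, and let $V=L^*$ be its dual, of dimension $k=5g+1$. For $P\in J$ let $e_P\in V$ be evaluation at $P$. It is nonzero because $1\in L$. A function $f:V\to\F_q$ is \emph{affine along $P$} if for every $p\in V$ the function $t\mapsto f(p+te_P)$ on $\F_q$ has the form $a+bt$.

\begin{definition}[Atoms]
Let $\cA$ be the space of functions that are affine along every $P\in J$. Let $M=\cA^*$ be its $\F_q$-dual, and let $n=\dim_{\F_2}M$. For $p\in V$ let $\phi(p)\in M$ be evaluation at $p$. The set of \emph{atoms} is
\[T=\{a\phi(p)\mid a\in\F_q^\times,\ p\in V\}.\]
\end{definition}

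The atoms generate $M$ as a group. Since $\cA$ contains all affine functions on $V$, an atom is nonzero and determines the pair $(a,p)$. We use this to identify $T$ with the abelian group $\F_q^\times\times V$, whose operation $(a,p)(a',p')=(aa',p+p')$ we write multiplicatively. Sums of atoms are always taken in $M$.

\begin{claim}\label{claim:dim}
$\dim\cA\ge2^g$.
\end{claim}
\begin{proof}
Choose a basis $\{w_i\}$ of $L$ in which $w_i$ has pole order $i$, and use the coordinates $y_i=p(w_i)$ on $V$. Let $H(p)$ be the $g\times g$ matrix with entries $H(p)_{ab}=p(w_{2g+a}w_{2g+b})$. The matrix $H(e_P)$ has rank at most one, and $H(p+te_P)=H(p)+tH(e_P)$. Hence all minors of $H(p)$ belong to $\cA$.

Order monomials lexicographically, with $y_i>y_j$ for $i>j$. The leading variable of $H_{ab}$ is $y_{4g+a+b}$. So the principal minor on $I\subseteq\{1,\dots,g\}$ has leading monomial $\prod_{a\in I}y_{4g+2a}$, which arises only from the identity permutation. Reduction modulo the polynomials $y_i^q-y_i$ fixes this monomial and does not increase any other. The $2^g$ principal minors are therefore linearly independent as functions.
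\end{proof}

For $p\in V$ and $P\in J$, let $w=\phi(p)+\phi(p+e_P)$, so that $\phi(p+te_P)=\phi(p)+tw$. The \emph{plane} $\Pi(p,P)$ is the $\F_q$-span of $\phi(p)$ and $w$. It has $q^2$ elements, and $a\phi(p)+bw$ is an atom exactly when $a\ne0$. A \emph{random plane} is one with $p$ and $P$ uniform.

\begin{definition}[Atom triples]
To sample a random \emph{atom triple} $(s,s',s'')$, sample a random plane $\Pi$. Then choose uniformly among the ordered triples of atoms of $\Pi$ that sum to zero.
\end{definition}

This is a triple distribution on $M$, and it has a convenient description in the group $T$. A \emph{type} is a tuple $\rho=(P,\alpha,t)\in J\times(\F_q\setminus\{0,1\})\times\F_q$. Put $\bar\rho=(P,1+\alpha,t)$ and $g_\rho=(\alpha,\frac t\alpha e_P)\in T$. In an atom triple, $s=(a,p')$ is uniform in $T$ and independent of $P$. Given $s$ and $P$, we have $s'=\alpha s+atw$ with $\alpha\notin\{0,1\}$ and $t$ uniform. Therefore
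\begin{equation}\label{eq:types}
(s,s',s'')=(s,\ sg_\rho,\ sg_{\bar\rho}),\qquad\text{with $s$ and $\rho$ uniform and independent.}
\end{equation}

\begin{claim}\label{claim:atoms}
The graph $(s,s')$ is an $\eps$-expander, and $\Cay(M,T)$ is a $2\eps$-expander.
\end{claim}
\begin{proof}
By \eqref{eq:types}, the first graph is a Cayley graph of $T$. The characters of $T$ are $(a,p)\mapsto\chi(a)(-1)^{\Tr p(u)}$, where $\chi$ is a character of $\F_q^\times$ and $u\in L$. The corresponding eigenvalue is $\E_\alpha\chi(\alpha)\cdot\Prob_P[u(P)=0]$. The first factor is $-\frac1{q-2}$ if $\chi\neq1$. The second is at most $6g/|J|\le\eps$ if $u\ne0$. The bound for $\Cay(M,T)$ follows from Claim~\ref{claim:bias}.
\end{proof}

\subsection{The construction of the complex}

\begin{definition}[The complex $X$]\label{def:X}
Sample two independent atom triples $(s_1,s_1',s_1'')$ and $(s_2,s_2',s_2'')$, and let
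\[(x,x',x'')=(s_1+s_2,\ s_1'+s_2',\ s_1''+s_2'').\]
Let $\mathcal E$ be the event that $x,x',x''$ are all nonzero. Then $X$ is the Cayley complex defined by the law of $(x,x',x'')$ conditioned on $\mathcal E$.
\end{definition}

Given $s_1$ and $s_2$, the $\F_q^\times$-components of $s_1'$ and $s_2'$ agree with probability at most $\frac1{q-2}$. The same holds for $s_1''$ and $s_2''$. So
\begin{equation}\label{eq:E}
\Prob[\neg\mathcal E\mid s_1,s_2]\le\eps\qquad\text{whenever }s_1\ne s_2.
\end{equation}
Also $\Prob[\neg\mathcal E]\le3/|T|\le3/q$. The generators of $X$ are all the nonzero sums of two atoms. They include the atoms, since $s=s'+s''$, and so $X$ is connected. Its degree is at most $|T|^2\le q^{10g+4}\le q^{14g}$. Together with Claim~\ref{claim:dim}, this proves the first item of Theorem~\ref{thm:formal}.

\subsection{Local spectral expansion}

\begin{proof}[Proof of Theorem~\ref{thm:formal}, item 2]
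Let $w$ be a real function on the generators with $\E[w(x)\one_{\mathcal E}]=0$. Set $w(0)=0$ and $W=\E w(x)^2$. All expectations here are unconditioned. By \eqref{eq:E}, symmetry and Cauchy--Schwarz,
\[|\E w(x)|\le\eps\sqrt W,\qquad|\E w(x)w(x')\one_{\neg\mathcal E}|\le\E w(x)^2\one_{\neg\mathcal E}\le\eps W.\]
The walk from $(s_1,s_2)$ to $(s_1',s_2')$ is a tensor product of two $\eps$-expanders, so $|\E w(x)w(x')|\le(\eps^2+\eps)W$. It follows that
\[\frac{|\E w(x)w(x')\one_{\mathcal E}|}{\E w(x)^2\one_{\mathcal E}}\le\frac{2\eps+\eps^2}{1-\eps}\le3\eps.\qedhere\]
\end{proof}

\section{Local testability}\label{sec:ltc}

The linear functions on $M$, restricted to $T$, form a binary code of dimension $n$ and length $\mathrm{poly}(n)$. In this section we show that a random atom triple tests this code. We will need the result for an arbitrary alphabet.

\begin{theorem}\label{thm:ltc}
Let $B$ be a vector space over $\F_2$ and let $\psi:T\to B$. There is a homomorphism $\sigma:M\to B$ such that
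\[\Prob_{s\in T}[\psi(s)\neq\sigma(s)]\le10^4\cdot\Prob[\psi(s)+\psi(s')+\psi(s'')\ne0].\]
\end{theorem}

We say that $\psi$ \emph{satisfies} a type $\rho$ if $\psi(s)+\psi(sg_\rho)+\psi(sg_{\bar\rho})=0$ for every $s\in T$. The theorem follows from two lemmas, one combinatorial and one algebraic.

\begin{lemma}[Decoding]\label{lem:decode}
Suppose $\psi$ fails the test with probability $\eta\le10^{-4}$. Then there is $\psi':T\to B$, at distance at most $100\eta$ from $\psi$, that satisfies at least $99\%$ of the types.
\end{lemma}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $J'\subseteq J$ with $|J'|>12g$. If $f:V\to\F_q$ is affine along every $P\in J'$, then $f\in\cA$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ltc}, assuming the lemmas]
We may assume that the failure probability is at most $10^{-4}$. It suffices to show that the function $\psi'$ of Lemma~\ref{lem:decode} extends to a homomorphism. Let $J'$ be the set of $P$ for which $\psi'$ satisfies at least $90\%$ of the types $(P,\alpha,t)$. By Markov's inequality, $|J'|\ge0.9|J|>12g$.

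Let $\Pi=\Pi(p,P)$ with $P\in J'$, and let $s\in\Pi$ be an atom. As $(\alpha,t)$ varies, $sg_{(P,\alpha,t)}$ takes $q(q-2)$ distinct values in $\Pi$. So for uniform $y\in\Pi$, with probability more than $\frac23$, both $y$ and $y+s$ are atoms and $\psi'(s)=\psi'(y)+\psi'(y+s)$. Now let $s,s',s''$ be any atoms of $\Pi$ with sum zero. By a union bound there is a $y$ for which
\[\psi'(s)=\psi'(y)+\psi'(y+s),\quad\psi'(s')=\psi'(y+s)+\psi'(y+s''),\quad\psi'(s'')=\psi'(y)+\psi'(y+s'').\]
Hence $\psi'(s)+\psi'(s')+\psi'(s'')=0$.

Let $\chi:B\to\F_2$ be linear. By what we just proved, for each $p$ the map $a\mapsto\chi\psi'(a\phi(p))$, extended by $0\mapsto0$, is additive on $\F_q$. So it equals $a\mapsto\Tr(af(p))$ for a unique $f(p)\in\F_q$. For $P\in J'$, $a\neq0$ and $t\notin\{0,1\}$, apply the same fact to the relation
\[a\phi(p+te_P)+a(1+t)\phi(p)+at\phi(p+e_P)=0.\]
Since $a$ is arbitrary, this gives $f(p+te_P)=(1+t)f(p)+tf(p+e_P)$. Thus $f\in\cA$ by Lemma~\ref{lem:rigid}. So $\chi\psi'$ is the restriction to $T$ of the linear function $x\mapsto\Tr x(f)$ on $M$. As this holds for every $\chi$, the function $\psi'$ respects every linear dependency among the atoms, and it extends to $M$.
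\end{proof}

\subsection{Decoding: proof of Lemma~\ref{lem:decode}}

Let $\theta=1/100$. Call a type \emph{active} if $\psi$ violates at most a $\theta$ fraction of the triples of that type. At most a fraction $\eta/\theta\le\theta$ of the types are inactive. The triples of a given type form an orbit under multiplication by $T$. So being active is a property of the triple itself, and it is preserved when the entries are permuted.

Choose $\psi'$ to minimize
\[\Prob[\text{the triple is active and $\psi'$ violates it}]+\theta\cdot\dist(\psi,\psi').\]
The minimum exists because this expression takes finitely many values. It is at most $\eta$, so $\dist(\psi,\psi')\le100\eta\le\theta$.

Let $D_\rho(s)=\psi'(s)+\psi'(sg_\rho)+\psi'(sg_{\bar\rho})$. Let $b_\rho(s)$ be the indicator that $\rho$ is active and $D_\rho(s)\ne0$. Put $b=\E_\rho b_\rho$ and $\mu=\E b$. Our goal is to show that $\mu=0$.

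Let $A$ be the walk operator of the graph $(s,s')$. Each $b_\rho$ has mean at most $\theta+3\dist(\psi,\psi')\le4\theta$, and hence so does $b$. By \eqref{eq:mix},
\begin{equation}\label{eq:ltcmix}
\langle b,Ab\rangle\le5\theta\mu\qquad\text{and}\qquad\E_\rho\langle b_\rho,Ab_\rho\rangle\le5\theta\mu.
\end{equation}
Since $T$ is abelian, two types $\rho,\tau$ span a $3\times3$ grid at $s$. Summing $\psi'$ over this grid by rows and by columns gives
\begin{equation}\label{eq:grid}
D_\rho(s)+D_\rho(sg_\tau)+D_\rho(sg_{\bar\tau})=D_\tau(s)+D_\tau(sg_\rho)+D_\tau(sg_{\bar\rho}).
\end{equation}

\paragraph{Atoms.}
The active violated triples that contain $s$ have total probability $3b(s)/|T|$. So by minimality, no change of the single value $\psi'(s)$ lowers $b(s)$ by more than $\theta$. Consider adding $D_\tau(s)$ to $\psi'(s)$, for a uniform type $\tau$. This replaces $D_\rho(s)$ by $D_\rho(s)+D_\tau(s)$, which is the sum of the other four terms of \eqref{eq:grid}. If $\tau$ is active, the new value of $b_\rho(s)$ is therefore at most $b_\rho(sg_\tau)+b_\rho(sg_{\bar\tau})+b_\tau(sg_\rho)+b_\tau(sg_{\bar\rho})$. Averaging over $\rho$ and $\tau$,
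\[b(s)\le4Ab(s)+2\theta.\]
Multiply by $b(s)$ and average over $s$. By \eqref{eq:ltcmix} we get $\E b^2\le22\theta\mu$.

\paragraph{Triples.}
If $D_\rho(s)\ne0$, then one of the other five terms of \eqref{eq:grid} is nonzero. Averaging over $\tau$,
\[b_\rho(s)\le b(s)+b(sg_\rho)+b(sg_{\bar\rho})+2Ab_\rho(s)+\theta.\]
Multiply by $b_\rho(s)$ and average over $s$ and $\rho$. By the symmetry of the triple distribution, each of the first three terms contributes $\E b^2$. We obtain $\mu\le(66+10+1)\theta\mu$, so $\mu=0$. Thus $\psi'$ satisfies every active type.\qed

\subsection{Rigidity: proof of Lemma~\ref{lem:rigid}}

The restriction of $f$ to a line could a priori have degree as large as $q-1$. Counting zeros on the curve can only handle degrees of order $\sqrt q$. We will therefore dispose of all degrees above two by a different argument, and count zeros only in degree two.

No nonzero element of $L$ vanishes on $J'$. So we may choose $P_1,\dots,P_k\in J'$ such that $e_{P_1},\dots,e_{P_k}$ is a basis of $V$. Let $z=(z_1,\dots,z_k)$ be the dual basis of $L$. In these coordinates $V=\F_q^k$ and $e_P=z(P)$.

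Let $\cA'$ be the space of functions that are affine along every point of $J'$. Each $f\in\cA'$ is affine in each coordinate, so it is given by a unique multilinear polynomial. Write $f_d$ for its homogeneous part of degree $d$.

\begin{claim}\label{claim:vanish}
For every $f\in\cA'$ and $d\ge2$ we have $f_d(z)=0$ in $K$.
\end{claim}

The claim shows that $t\mapsto f(te_P)$ is affine for all $P\in J$. Since $\cA'$ is closed under translations, the lemma follows.

\begin{proof}[Proof of Claim~\ref{claim:vanish}]
We use induction on the degree of $f$. The derivative $\partial_if$ equals $f(\cdot+e_{P_i})-f$, so it lies in $\cA'$. Write $\partial_I=\prod_{i\in I}\partial_i$. The induction hypothesis, applied to $\partial_If$, gives
\begin{equation}\label{eq:derivs}
(\partial_If_d)(z)=0\qquad\text{for }1\le|I|\le d-2.
\end{equation}

First let $d\ge3$, and put $h=f_d(z)\in L_{6gd}$. In the expansion $f_d(z+y)=\sum_I(\partial_If_d)(z)\prod_{i\in I}y_i$, only the terms with $|I|\in\{0,d-1,d\}$ survive. Hence
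\[f_d(z+y)=h+\sum_iz_i\cdot(\partial_if_d)(y)+f_d(y).\]
Substitute $y=z(Q)$, where $Q\ne P_\infty$ is any point of the curve over $\overline\F_q$. The middle sum vanishes, by the case $|I|=1$ of \eqref{eq:derivs} evaluated at $Q$. As the characteristic is two, we are left with
\[h-h(Q)=f_d(z-z(Q)).\]
Every $z_i-z_i(Q)$ vanishes at $Q$. So $h-h(Q)$ vanishes to order at least $d$ at $Q$, for every such $Q$.

Suppose that $h$ is not constant. Write $h=h_0^{2^r}$, where $h_0\in K$ is not a square. For some $Q$ the function $h_0-h_0(Q)$ has a simple zero at $Q$, and therefore $2^r\ge d$. It follows that $h_0\in L_{6g}=L$. But $h(P_i)=0$ for all $i$, because a multilinear form of degree at least two vanishes on the basis vectors. So $h_0$ is an element of $L$ that vanishes at $P_1,\dots,P_k$, and hence $h_0=0$. This is a contradiction. Thus $h$ is constant, and $h=h(P_1)=0$.

It remains to treat $d=2$. We now know that $f(te_P)=f_0+tf_1(e_P)+t^2f_2(e_P)$. For $P\in J'$ this function is affine, and since $q>2$ we get $f_2(e_P)=0$. So $f_2(z)\in L_{12g}$ has more than $12g$ zeros, and it vanishes.
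\end{proof}

\section{Coboundary expansion}\label{sec:cob}

In this section we prove the third item of Theorem~\ref{thm:formal}. We fix a group $\Gamma$ and work in the group $\cG$ of lifts from Section~\ref{sec:lifts}. No constant depends on $\Gamma$, $q$ or $g$.

\subsection{A proof roadmap}

The three steps from the introduction are the following three lemmas. In all of them $(s,s',s'')$ is a random atom triple, and $s,t$ are independent uniform atoms. We set $\theta=10^{-8}$ and assume $\eps\le\theta/2$. Thus $\Cay(M,T)$ is a $\theta$-expander.

\begin{lemma}[From generators to atoms]\label{lem:unpack}
There is an absolute constant $C$ such that the following holds. Let $f$ be a cochain on $X$, with lifts $\Lambda(x)$, and set $\Lambda(0)=1$. Then there are involutive lifts $\pi_s$ of the atoms such that each of
\[\E\dist(\pi_s\pi_{s'},\pi_{s''}),\qquad\E\dist(\pi_s\pi_t,\Lambda(s+t)),\qquad\E\dist(\pi_s\pi_t,\pi_t\pi_s)\]
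is at most $C(\wt(\delta f)+\eps)$.
\end{lemma}

\begin{definition}
A family $(\pi'_s)_{s\in T}$ of involutive lifts is \emph{mostly commuting} if there is a set $T'\subseteq T$ of density at least $1-\theta$ with the following property. For every $s\in T'$, the lift $\pi'_s$ commutes with $\pi'_t$ for at least $(1-2\theta)|T|$ atoms $t$.
\end{definition}

\begin{lemma}[Exact commutation]\label{lem:commute}
Let $\pi_s$ be involutive lifts of the atoms with $\E\dist(\pi_s\pi_t,\pi_t\pi_s)\le\theta^3$. Then there is a mostly commuting family with $\E\dist(\pi_s,\pi_s')\le\theta^2$.
\end{lemma}

\begin{lemma}[Finding a section]\label{lem:section}
Let $(\pi'_s)$ be a mostly commuting family with $\E\dist(\pi'_s\pi'_{s'},\pi'_{s''})\le\theta$. Then there is a section $\sigma$ with $\Prob_s[\sigma(s)\neq\pi'_s]\le1/250$.
\end{lemma}

These lemmas only bring a cochain within a small constant distance of a coboundary. From there, local spectral expansion gives a linear bound. Statements of this kind are well known \cite{KKL16,KM21}, and we prove the one we need in Appendix~\ref{app:small}.

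\begin{lemma}[Small cochains]\label{lem:small}
Let $Y$ be a $\lambda$-local spectral expander with $\lambda\le1/56$, whose underlying graph is a $2\lambda$-expander. Every cochain $f$ on $Y$ with $\dist(f,B^1)\le1/16$ satisfies $\dist(f,B^1)\le10\wt(\delta f)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:formal}, item 3]
Let $\beta=\eps_0=\min\{\theta/2,\theta^3/(2C)\}$, and let $f$ be a cochain. If $\wt(\delta f)\ge\beta$ there is nothing to prove. Otherwise Lemma~\ref{lem:unpack} gives lifts $\pi_s$ for which all three errors are at most $\theta^3$. Lemma~\ref{lem:commute} gives a mostly commuting family $(\pi'_s)$, and
\[\E\dist(\pi'_s\pi'_{s'},\pi'_{s''})\le\theta^3+3\theta^2\le\theta.\]
Lemma~\ref{lem:section} now gives a section $\sigma$ with $\E\dist(\pi_s,\sigma(s))\le\theta^2+1/250\le1/200$. Since $\sigma(s+t)=\sigma(s)\sigma(t)$,
\[\E\dist(\Lambda(s+t),\sigma(s+t))\le\theta^3+1/100.\]
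A random generator of $X$ is distributed as $s+t$ conditioned on an event of probability at least $\frac12$. Hence $\dist(f,B^1)\le1/16$. By item 2 and Claim~\ref{claim:bias}, we may apply Lemma~\ref{lem:small} with $\lambda=3\eps$. It gives $\wt(\delta f)\ge\frac1{10}\dist(f,B^1)\ge\beta\dist(f,B^1)$.
\end{proof}

\subsection{Step I: proof of Lemma~\ref{lem:unpack}}

Extend $\Lambda$ to all of $M$ by choosing arbitrary involutive lifts of the remaining vectors. For random elements $U,U'$ of $\cG$, write $U\approx U'$ if $\E\dist(U,U')=O(\wt(\delta f)+\eps)$. Since the metric is invariant, we may multiply and chain a bounded number of such relations.

Let $\Pi_1,\Pi_2$ be independent random planes. Given the planes, call a random vector \emph{uniform} if it is the sum of independent uniform elements of $\Pi_1$ and $\Pi_2$. Let $x,y$ be independent and uniform. The pair $(x,x')$ that defines $X$ is obtained from $(x,y)$ by conditioning on six vectors being atoms, and then on $\mathcal E$. So the two laws are at total variation distance $O(1/q)$. By \eqref{eq:wt},
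\begin{equation}\label{eq:blr}
\Lambda(x)\Lambda(y)\approx\Lambda(x+y).
\end{equation}
The same holds for any pair whose law is within $O(1/q)$ of this one.

Define
\[Q(s,y)=\Lambda(y)\Lambda(y+s),\]
which is a lift of $s$. These elements satisfy the exact identities
\begin{equation}\label{eq:Q}
Q(s,y)\,Q(t,y+s)=Q(s+t,y),\qquad Q(0,y)=1.
\end{equation}

\begin{claim}\label{claim:pi}
There are involutive lifts $\pi_s$ of the atoms such that $Q(s,y)\approx\pi_s$. Here, given the planes, $s$ is a uniform atom of $\Pi_1$, and $y$ is uniform and independent of $s$.
\end{claim}
\begin{proof}
Let $(u,u',u'')$ be a random atom triple of $\Pi_2$, and let $\alpha,\alpha'$ be uniform in $\F_q\setminus\{0,1\}$. All these choices are independent of each other and of $s,y$, given the planes.

Put $x=\alpha s+u$. Each of $x$ and $x+s$ is a sum of independent uniform atoms of the two planes, so it is within $2/q$ of uniform. Each of $y$ and $y+s$ is uniform and independent of $(s,x)$. Applying \eqref{eq:blr} twice,
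\[\Lambda(y)\Lambda(x)\approx\Lambda(x+y)\approx\Lambda(y+s)\Lambda(x+s).\]
Multiply by $\Lambda(y)$ on the left and by $\Lambda(x+s)$ on the right. This gives $Q(s,x)\approx Q(s,y)$. The same argument applies to $\alpha's+u'$, so
\[Q(s,\alpha s+u)\approx Q(s,y)\approx Q(s,\alpha's+u').\]

Now forget the planes. The atom $s$ is independent of $(\alpha,u,\alpha',u')$. The pair $((\alpha,u),(\alpha',u'))$ is a random edge in an $\eps$-expander, by Claim~\ref{claim:atoms}. For fixed $s$, apply \eqref{eq:poincare} to the label that $Q(s,\alpha s+u)$ gives to each $v\in M$, and average over $v$. We get $Q(s,\alpha s+u)\approx Q(s,\tilde\alpha s+\tilde u)$ for an independent copy $(\tilde\alpha,\tilde u)$ of $(\alpha,u)$. Fixing the best $(\tilde\alpha,\tilde u)$ for each $s$ yields lifts $\tilde\pi_s$ with $Q(s,y)\approx Q(s,\alpha s+u)\approx\tilde\pi_s$.

The pair $(s,y+s)$ has the same law as $(s,y)$. So $\tilde\pi_s^2\approx Q(s,y)Q(s,y+s)=1$. Write $\tilde\pi_s=(s,c)$, and reset $c$ to $1$ on every pair $\{v,v+s\}$ with $c(v)c(v+s)\ne1$. The result is an involutive lift $\pi_s$ with $\dist(\pi_s,\tilde\pi_s)\le\dist(\tilde\pi_s^2,1)$.
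\end{proof}

We can now verify the three bounds. Let $(s,s',s'')$ be a random atom triple of $\Pi_1$, and let $y$ be uniform and independent of it. Each of the pairs $(s,y)$, $(s',y+s)$ and $(s'',y)$ has the law in Claim~\ref{claim:pi}. By \eqref{eq:Q},
\[\pi_s\pi_{s'}\approx Q(s,y)Q(s',y+s)=Q(s'',y)\approx\pi_{s''}.\]

Next let $s\in\Pi_1$ and $t\in\Pi_2$ be uniform atoms, so that $s,t$ are independent and uniform in $T$. The two planes play symmetric roles, so $(t,y+s)$ also has the law in Claim~\ref{claim:pi}. The pair $(y,y+s+t)$ is within $2/q$ of a pair of independent uniform vectors. By \eqref{eq:Q} and \eqref{eq:blr},
\[\pi_s\pi_t\approx Q(s,y)Q(t,y+s)=\Lambda(y)\Lambda(y+s+t)\approx\Lambda(s+t).\]
Exchanging $s$ and $t$ gives $\pi_t\pi_s\approx\Lambda(s+t)\approx\pi_s\pi_t$.\qed

\subsection{Step II: proof of Lemma~\ref{lem:commute}}

A family $\pi'$ of involutive lifts of the atoms is a labeling of the directed edges of $\Cay(M,T)$ by $\Gamma$, in which opposite edges have inverse labels. The \emph{square} $(v;s,t)$ is the closed walk $v,\ v+s,\ v+s+t,\ v+t,\ v$. It is \emph{flat} if the product of its labels is $1$. This does not depend on the starting corner or the orientation, and it always holds when $s=t$. The distance $\dist(\pi'_s\pi'_t,\pi'_t\pi'_s)$ is the fraction of $v$ for which $(v;s,t)$ is not flat.

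\begin{observation}\label{obs:cube}
If five faces of a labeled $3$-dimensional cube are flat, then so is the sixth.
\end{observation}

This holds because the five faces form a disk bounded by the sixth. We will apply it to the cube spanned by atoms $s,t,u$ at a vertex $v$. We always copy the labels to an abstract cube, so coincidences between its vertices do not matter.

Choose a family $\pi'$ of involutive lifts, a set $T'\subseteq T$ and a symmetric set $G\subseteq T'\times T'$ that together minimize
\begin{align*}
\Phi={}&\E_{s,t}\big[\one_G(s,t)\dist(\pi'_s\pi'_t,\pi'_t\pi'_s)\big]+\theta\Prob_{s,t}\big[(s,t)\in(T'\times T')\setminus G\big]\\
&+\theta^2\Prob_s[s\notin T']+\theta\E_s\dist(\pi_s,\pi'_s).
\end{align*}
Again the expression takes finitely many values. The choice $(\pi,T,T\times T)$ shows that $\Phi\le\theta^3$. Hence $\E\dist(\pi_s,\pi'_s)\le\theta^2$, and $T'$ has density at least $1-\theta$. Minimality has two further consequences.
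\begin{enumerate}
\item[(a)] If $(s,t)\in G$ then $\dist(\pi'_s\pi'_t,\pi'_t\pi'_s)\le\theta$. Otherwise removing $(s,t)$ and $(t,s)$ from $G$ would lower $\Phi$.
\item[(b)] If $s\in T'$ then $\Prob_t[(s,t)\notin G]\le2\theta$. Indeed, removing $s$ from $T'$ and its pairs from $G$ raises the third term by $\theta^2/|T|$. It lowers the second term by at least $\frac{\theta}{|T|}\Prob_t[t\in T',(s,t)\notin G]$. So this last probability is at most $\theta$.
\end{enumerate}

Let $b_{s,t}(v)$ be the indicator that $(s,t)\in G$ and $(v;s,t)$ is not flat under $\pi'$. Put
\[b_s=\E_tb_{s,t},\qquad b=\E_sb_s,\qquad\mu=\E_vb(v).\]
By (b), it suffices to prove that $\mu=0$. Let $A$ be the walk operator of $\Cay(M,T)$. By (a), all the functions $b_{s,t}$, $b_s$ and $b$ have mean at most $\theta$. So by \eqref{eq:mix}, each of them satisfies
\begin{equation}\label{eq:cubemix}
\langle w,Aw\rangle\le2\theta\E w.
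\end{equation}

\paragraph{Vertices.}
Suppose we relabel the edges at a vertex $v$. The first term of $\Phi$ changes by $4/|M|$ times the change in $b(v)$. The last term grows by at most $2\theta/|M|$. So no relabeling lowers $b(v)$ by more than $\theta$.

Choose a uniform atom $u$. Give each edge $(v,v+s)$ the product of the old labels along the path $v,\ v+u,\ v+u+s,\ v+s$. In the cube spanned by $s,t,u$, this makes the faces $(v;s,u)$ and $(v;t,u)$ flat. By Observation~\ref{obs:cube}, the new square $(v;s,t)$ is flat whenever the old squares $(v+u;s,t)$, $(v+s;t,u)$ and $(v+t;s,u)$ are flat. For $(s,t)\in G$, both $(s,u)$ and $(t,u)$ are in $G$ except with probability $4\theta$. Averaging over $s,t,u$,
\[b(v)\le3Ab(v)+5\theta.\]
Multiplying by $b(v)$, averaging and using \eqref{eq:cubemix} gives $\E b^2\le11\theta\mu$.

\paragraph{Edges.}
Let $s\in T'$, and suppose we relabel the single edge $\{v,v+s\}$. The first term of $\Phi$ changes by $8/(|M||T|)$ times the change in $b_s(v)$. The last term grows by at most $2\theta/(|M||T|)$. So no relabeling lowers $b_s(v)$ by more than $\theta$.

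Choose a uniform atom $t$, and give the edge the product of the old labels along $v,\ v+t,\ v+t+s,\ v+s$. By Observation~\ref{obs:cube}, the new square $(v;s,u)$ is flat whenever the old squares
\[(v;t,u),\qquad(v+s;t,u),\qquad(v+t;s,u),\qquad(v+u;s,t)\]
are flat. Both $(s,t)$ and $(t,u)$ are in $G$ except with probability $4\theta$. Averaging over $t$ and $u$,
\[b_s(v)\le b(v)+b(v+s)+2Ab_s(v)+5\theta.\]
This also holds for $s\notin T'$, since then $b_s=0$. Multiply by $b_s(v)=b_s(v+s)$ and average over $v$ and $s$. We get
\[\E_{s,v}b_s(v)^2\le2\E b^2+4\theta\mu+5\theta\mu\le31\theta\mu.\]

\paragraph{Squares.}
Let $(s,t)\in G$. If $(v;s,t)$ is not flat, then for every $u$ some other face of the cube spanned by $s,t,u$ is not flat. Averaging over $u$,
\[b_{s,t}(v)\le b_s(v)+b_s(v+t)+b_t(v)+b_t(v+s)+Ab_{s,t}(v)+4\theta.\]
Multiply by $b_{s,t}(v)$ and average over $v,s,t$. By the symmetries of a square, each of the first four terms contributes $\E b_s(v)^2$. We obtain $\mu\le(124+2+4)\theta\mu$, and hence $\mu=0$.\qed

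\subsection{Step III: proof of Lemma~\ref{lem:section}}

Since $\Cay(M,T)$ is a $\theta$-expander, a proper subgroup of $M$ contains at most a $\frac{1+\theta}2$ fraction of the atoms. In particular, any three quarters of the atoms generate $M$.

Call an atom triple \emph{exact} if its entries are in $T'$ and $\pi'_s\pi'_{s'}\pi'_{s''}=1$. The lifts are involutive, so this does not depend on the order of the entries.

\begin{claim}\label{claim:exact}
A random atom triple is exact with probability at least $1-4\theta$.
\end{claim}
\begin{proof}
Suppose the entries are in $T'$, and write $\pi'_s\pi'_{s'}\pi'_{s''}=(0,\zeta)$. This element commutes with $\pi'_t$ for at least a $1-6\theta$ fraction of the atoms $t$. For each such $t$ and every $v$, the labels $\zeta(v)$ and $\zeta(v+t)$ are conjugate. These atoms generate $M$, so $\zeta$ equals $1$ either everywhere or nowhere. Thus a triple in $T'$ that is not exact has $\dist(\pi'_s\pi'_{s'},\pi'_{s''})=1$. Such triples have probability at most $\theta$. The triples that leave $T'$ have probability at most $3\theta$.
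\end{proof}

\begin{claim}\label{claim:core}
There is a set $T''\subseteq T'$ of density at least $1-9\theta$ such that the lifts $\pi'_s$, $s\in T''$, commute pairwise.
\end{claim}
\begin{proof}
Call a set of atoms \emph{closed} if no exact triple has exactly one entry in it. A union of closed sets is closed. Let $Z$ be a closed set of density $p$. By Claim~\ref{claim:exact}, Claim~\ref{claim:atoms} and \eqref{eq:mix},
\[p=\Prob[s\in Z]\le4\theta+2\Prob[s,s'\in Z]\le4\theta+2(p+\eps)p.\]
So $p\le10\theta$ implies $p\le8\theta$.

For $t\in T'$, let $Z_t$ be the set of $s\in T'$ such that $\pi'_s$ does not commute with $\pi'_t$. It has density at most $2\theta$. It is closed, because an element that commutes with two lifts of an exact triple commutes with the third. Form the union of the sets $Z_t$ one at a time. If the density is at most $8\theta$ before a step, then it is at most $10\theta$ after it, and hence again at most $8\theta$. So we may take $T''=T'\setminus\bigcup_{t\in T'}Z_t$.
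\end{proof}

Let $B\le\cG$ be the subgroup generated by the lifts $\pi'_s$ with $s\in T''$. It is generated by commuting involutions, so it is a vector space over $\F_2$. Define $\psi:T\to B$ by $\psi(s)=\pi'_s$ for $s\in T''$, and $\psi(s)=1$ otherwise. This function passes the test on every exact triple inside $T''$. So it fails with probability at most $4\theta+27\theta$. By Theorem~\ref{thm:ltc}, there is a homomorphism $\sigma:M\to B$ with
\[\Prob_s[\sigma(s)\ne\pi'_s]\le31\cdot10^4\theta+9\theta\le1/250.\]
The vectors $x$ for which $\sigma(x)$ is a lift of $x$ form a subgroup of $M$. It contains more than three quarters of the atoms, so it is all of $M$. Hence $\sigma$ is a section.\qed

\section{Coboundary expansion without isoperimetry}\label{sec:iso}

A \emph{contraction} of a closed walk reduces it to a point by moves of two kinds. A backtracking move inserts or deletes a segment $(u,v,u)$, and is free. A triangle move replaces one side of a triangle by the other two, or conversely, and is counted.

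\begin{proposition}\label{prop:iso}
Let $Y$ be a connected Cayley complex over $\F_2^n$ of diameter $D$. If $Y$ satisfies an $R$-isoperimetric inequality, then $R\ge\lfloor D/2\rfloor$.
\end{proposition}

A Cayley graph of degree $m$ has $(m+1)^D\ge2^n$, so Theorem~\ref{thm:iso} follows. A cone of area $R$ yields an $R$-isoperimetric inequality \cite[Section 5]{DLW25}. Hence every cone in our complexes has area $\Omega_\lambda(n/\log n)$.

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
We use the standard method of projecting to the plane. Let $\ell=\lfloor D/2\rfloor$, and choose generators $x_1,\dots,x_\ell,y_1,\dots,y_\ell$ whose sum is at distance $2\ell$ from $0$. The group is abelian, so the sum of any $j$ of them is at distance exactly $j$ from $0$. Put $a_i=x_1+\dots+x_i$ and $b_j=y_1+\dots+y_j$. Let $\gamma$ be the closed walk of length $4\ell$ traced by $a_i+b_j$ as $(i,j)$ goes around the boundary of $[0,\ell]^2$.

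Map each vertex $v$ to the point $F(v)=(d(0,v),d(a_\ell,v))\in\mathbb R^2$, where $d$ is the graph distance. Then $F(a_i+b_j)=(i+j,\ \ell-i+j)$. So the polygon $F(\gamma)$ has signed area $\pm2\ell^2$. A backtracking move does not change the signed area. The image of a triangle lies in a unit square, so a triangle move changes the signed area by at most $\frac12$. Every contraction of $\gamma$ therefore uses at least $4\ell^2$ triangles.
\end{proof}

\appendix

\section{Small cochains}\label{app:small}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Put $\eta=\wt(\delta f)$ and $\omega=\dist(f,B^1)$. Replacing $f(u,v)$ by $g(u)^{-1}f(u,v)g(v)$ changes neither quantity. So we may assume that the set $Z$ of edges with $f\ne1$ has measure $\omega$. Let $(v,u,w)$ be a random ordered triangle, and let $b(v)=\Prob[vu\in Z\mid v]$. Then $\E b=\omega$.

At each vertex $v$, the most likely value of $f(v,u)$ is $1$. Otherwise a change of $g$ at $v$ would lower the measure of $Z$. Hence two independent neighbors of $v$ receive different values with probability at least $b(v)$. If $f(v,u)\neq f(v,w)$, then the triangle is violated or $uw\in Z$. Applying \eqref{eq:poincare} in the link of $v$,
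\[(1-\lambda)b(v)\le\Prob[\text{$vuw$ is violated}\mid v]+\Prob[uw\in Z\mid v].\]
Multiplying by $b(v)$ and averaging gives $\E b^2\le2\eta+2\E[b(v)\one_Z(uw)]$.

To bound the last term we condition on $u$, so that $(v,w)$ is a random edge in the link of $u$. Expansion of this link, Cauchy--Schwarz, and \eqref{eq:mix} in the underlying graph give
\[\E[b(v)\one_Z(uw)]\le\E[b(v)b(u)]+\lambda\sqrt{\omega\E b^2}\le\omega^2+3\lambda\omega.\]
So $\E b^2\le2\eta+2\omega^2+6\lambda\omega$.

Finally, a triangle with exactly one edge in $Z$ is violated. Using \eqref{eq:mix} in the link of $v$,
\[\omega\le\eta+2\Prob[vu,vw\in Z]\le\eta+2\E b^2+2\lambda\omega\le5\eta+(4\omega+14\lambda)\omega\le5\eta+\omega/2.\qedhere\]
\end{proof}

\section{A degree lower bound}\label{app:lower}

The homology of Cayley complexes over $\F_2^n$ was studied by Golowich \cite{Gol23}. Here we combine a count of bilinear forms with a greedy choice of quotient.

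Let $S\subseteq W\setminus\{0\}$ span a vector space $W$ over $\F_2$. A \emph{relation} is a set $\{s,t,s+t\}\subseteq S$. Call $(W,S)$ \emph{filled} if the cycle space of $\Cay(W,S)$ over $\F_2$ is spanned by its $3$-cycles. The generating set in Theorem~\ref{thm:lower} is filled.

\begin{claim}\label{claim:forms}
If $(W,S)$ is filled and has $r$ relations, then $\binom{\dim W}2\le|S|+r$.
\end{claim}
\begin{proof}
Consider the bilinear forms $H$ on $W$ with $H(s,s)=0$ for all $s\in S$, and $H(s,t)=0$ for all relations $\{s,t,s+t\}$. The first requirement makes $H$ alternating on the span of each relation. So there are at most $|S|+r$ linear conditions in total.

For such a form, $f(v,v+s)=H(v,s)$ is a well-defined function on undirected edges. Its sum around the $3$-cycle $v,\ v+s,\ v+s+t$ is $H(s,t)=0$. Since $(W,S)$ is filled, $f$ sums to zero around every cycle. Around the square $(v;s,t)$ its sum is $H(s,t)+H(t,s)$. As $S$ spans $W$, the form $H$ is symmetric. The symmetric forms have codimension $\binom{\dim W}2$, and the claim follows.
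\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $(W,S)$ be filled and let $s\in S$. Put $W'=W/\langle s\rangle$, and let $S'$ be the set of nonzero images of elements of $S$. Then $(W',S')$ is filled. Indeed, a closed walk in the quotient lifts to a walk in $\Cay(W,S)$, which can be closed by at most one edge labeled $s$. This closed walk is a sum of $3$-cycles, and each of them projects to a $3$-cycle or to zero. Moreover, if $s$ belongs to $j$ relations then $|S'|=|S|-j-1$.

Start with $\F_2^n$ and its $m$ generators. As long as some generator belongs to at least $2m/n$ relations, pass to the quotient by that generator. This stops after at most $n/2$ steps. We reach a filled pair of dimension at least $n/2$, with at most $m$ generators and at most $2m^2/(3n)$ relations. By Claim~\ref{claim:forms}, and since $m\ge n\ge4$,
\[\frac{n^2}{16}\le\frac{n(n-2)}8\le m+\frac{2m^2}{3n}\le\frac{5m^2}{3n}.\]
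Hence $m\ge n^{3/2}/6$.
\end{proof}

\end{document}
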